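\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\PSS}{\operatorname{PSS}}
\newcommand{\id}{\operatorname{id}}

\title[Commuting Hamiltonian homeomorphisms]{Common fixed points of commuting Hamiltonian homeomorphisms}
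\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the common fixed point theorems of Lima and Handel from surfaces to
pairs of Hamiltonian homeomorphisms in every dimension. On a closed symplectic
manifold with nonzero Euler characteristic, two commuting topological
Hamiltonian flows have a common fixed point. Two commuting Hamiltonian
homeomorphisms of such a manifold have a common fixed point if it is
symplectically aspherical, and a common finite orbit if it is simply connected
and monotone. On $\CP^n$ there is an orbit whose size divides $n+1$, and this
is sharp.

The proofs rest on an inequality for pairs of maps that need not commute. The
norm of their commutator bounds the squared lengths of two intersecting paths,
each of which joins a point to its image under one of the maps. The constant is
universal, so the inequality passes to uniform limits. We obtain it by applying
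the length--area method to holomorphic sections over a punctured torus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
A homeomorphism isotopic to the identity on a closed manifold with
$\chi\ne0$ has a fixed point. It is a classical problem to decide when
commuting maps must share one. Lima \cite{Lima} proved that commuting flows on a
surface with $\chi\neq0$ do. Bonatti \cite{Bon89,Bon90} treated surface
diffeomorphisms near the identity, and Handel \cite{Handel} and Franks, Handel
and Parwani \cite{FHP1,FHP2} removed the closeness assumption. On the sphere
the conclusion is an orbit with at most two points. Much less is known in higher
dimensions; see \cite{Bon92} for analytic vector fields in dimensions three and
four, and \cite{BLFM} for an account of the problem for homeomorphisms.

We study this problem in $C^0$ symplectic topology. Let $(M^{2n},\omega)$ be
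closed and connected. A homeomorphism of $M$ is \emph{symplectic} if it is a
uniform limit of symplectomorphisms, and \emph{Hamiltonian} if it is a uniform
limit of Hamiltonian diffeomorphisms. A continuous flow $(f_t)$ is a
\emph{topological Hamiltonian flow} if, for $t\in[0,1]$, it is a uniform limit of
smooth Hamiltonian isotopies whose Hamiltonians converge uniformly \cite{OM}.

Symplectic fixed point theorems need not survive such limits. Buhovsky,
Humili\`ere and Seyfaddini \cite{BHS1} constructed, on every $M$ of dimension at
least four, a Hamiltonian homeomorphism with a single fixed point, so the Arnold
conjecture fails for these maps. They also point out that hardly anything is
known about the fixed points of Hamiltonian homeomorphisms in these dimensions.
We show that the common fixed point property does survive. Write $L(g)$ for the
Lefschetz number.

\begin{theorem}[Flows; Subsection~\ref{ss:flows}]\label{t:flows}
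Let $(M,\omega)$ be any closed connected symplectic manifold. Suppose that a
symplectic homeomorphism $g$ with $L(g)\ne0$ commutes with a topological
Hamiltonian flow. Then $g$ fixes a stationary point of the flow. If
$\chi(M)\ne0$, any two commuting topological Hamiltonian flows have a common
stationary point.
\end{theorem}

For two smooth flows this is elementary. If $\{F,G\}=0$, then
$|X_F+JX_G|^2=|X_F|^2+|X_G|^2$, and the Poincar\'e--Hopf theorem applies. A
topological Hamiltonian flow has no generating vector field, and neither do the
maps in the next two results.

\begin{theorem}[Aspherical manifolds; Subsection~\ref{ss:aspherical}]\label{t:asph}
Suppose that $\omega$ and $c_1$ vanish on $\pi_2(M)$. Let $f$ be a Hamiltonian
homeomorphism and $g$ a symplectic homeomorphism commuting with it. Then every
essential Nielsen class of $g$ contains a fixed point of $f$. In particular, if
$\chi(M)\ne0$, any two commuting Hamiltonian homeomorphisms have a common fixed
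point.
\end{theorem}

\begin{theorem}[Monotone manifolds; Subsections~\ref{ss:monotone} and~\ref{ss:projective}]\label{t:mono}
Let $M$ be simply connected and positively monotone, with $\chi(M)\ne0$. If $f$
and $g$ are commuting Hamiltonian homeomorphisms, then $\Fix(f)$ contains a
periodic point of $g$. For $M=\CP^n$ it contains one whose period divides $n+1$.
\end{theorem}

Theorem~\ref{t:asph} applies to products of surfaces of genus at least two and to
compact ball quotients. Theorem~\ref{t:mono} applies to every Fano manifold with
$\chi\neq0$, with a K\"ahler form in the anticanonical class. No finiteness or
regularity of the fixed point sets is assumed. To our knowledge these are the
first common fixed point theorems for Hamiltonian homeomorphisms in dimension
greater than two. We do not treat three or more commuting maps. For discrete
pairs we also leave open the manifolds not covered by Theorems~\ref{t:asph}
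and~\ref{t:mono}.

\subsection{The commutator inequality}

{\it The difficulty.}
Smooth approximations $f_k,g_k$ of commuting homeomorphisms need not commute,
and their derivatives are unbounded. A theorem about commuting diffeomorphisms
therefore gives no information about them. We need an estimate for arbitrary
pairs, with a constant that does not depend on the pair.

{\it The quantity to estimate.}
Fix an $\omega$-compatible almost complex structure $J_0$, and measure lengths
with the metric $\omega(\cdot,J_0\cdot)$.

\begin{definition}[Crosses]
An \emph{$r$-cross} for $(f,g)$ is a pair of paths
$\alpha,\beta\colon[0,1]\to M$, each of length at most $r$, whose images meet
and which satisfy
\[
 \alpha(1)=f(\alpha(0)),\qquad \beta(1)=g(\beta(0)).
\]
Let $\delta(f,g)$ be the infimum of the $r$ for which an $r$-cross exists.
\end{definition}

If $f_k\to f$ and $g_k\to g$ uniformly and $\delta(f_k,g_k)\to0$, then $f$ and
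$g$ have a common fixed point. For $\tilde f$ in the universal cover $\tHam(M)$,
lying over $f$, and for $g\in\Symp(M)$, put
\[
 [\tilde f,g]=(g^{-1}\tilde f^{-1}g)\,\tilde f\in\tHam(M).
\]
Let $\|\cdot\|$ and $\gamma$ be the Hofer and spectral pseudo-norms on $\tHam(M)$.

\begin{theorem}[Commutator inequality; Propositions~\ref{p:hofer} and~\ref{p:spectral}]\label{t:ineq}
If $L(g)\ne0$, then
\[
 2\,\delta(f,g)^2\le\bigl\|[\tilde f,g]\bigr\|.
\]
If moreover $M$ is symplectically aspherical or positively monotone, then
\[
 2\,\delta(f,g)^2\le\gamma\bigl([\tilde f,g]\bigr).
\]
\end{theorem}

{\it The method.}
The pair defines a flat bundle over a punctured square torus, whose holonomy
around the puncture is the commutator. The condition $L(g)\neq0$ forces a
holomorphic section, and the norm of the commutator bounds its energy. We use
$J_0$ over almost the whole square and confine the effect of $f$ and $g$ to a
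thin collar of its boundary. Some horizontal segment and some vertical segment
then have short images, and these images form a cross. The derivatives of $f$
and $g$ enter only through a term that tends to zero with the width of the
collar.

\subsection{The $C^0$ ingredients}
It remains to show that the commutators of the approximations are small. For
flows this follows from the uniqueness of continuous Hamiltonians
\cite{Vit,BS}. For aspherical manifolds and $\CP^n$ it follows from the
$C^0$-continuity of $\gamma$ \cite{BHS2,Shel,Kaw}. For the other manifolds in
Theorem~\ref{t:mono} we do not use continuity of $\gamma$. We pass to
$M\times M$ and replace the fundamental class by a suitable invertible quantum
homology class.

\subsection{Related work}
Counts of sections over a torus with commuting smooth monodromies appear in
Tonkonog's elliptic relation \cite{Ton}, which was proposed by Seidel. The
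sections of zero energy there are the common fixed points of the two maps. When
one monodromy is trivial, the count was computed by Ionel and Parker \cite{IP}.
Entov \cite{Ent} used Hamiltonian connections over punctured surfaces to bound
Hofer distances. A square-root estimate for the displacement of a single map is
due to Joksimovi\'c and Seyfaddini \cite{JS}; its constant involves the
derivative of the map. The length--area method is classical in conformal
geometry, and the passage from traces to periodic points is Fuller's argument
\cite{Ful}. Appendix~\ref{a:units} uses constructions of Seyfaddini \cite{Sey}
and of \cite{BHS2}, together with constant pairs of pants as in \cite{CGG}.

\subsection{Organization}
Section~\ref{s:sections} proves the commutator inequality for smooth maps, with
the refinements needed later. Section~\ref{s:homeo} deduces the three fixed
point theorems and gives examples. Appendix~\ref{a:units} constructs the
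invertible classes used for monotone manifolds.

\section{Holomorphic sections over the torus}\label{s:sections}

\noindent{\it Roadmap.}
The proof has three stages.
\begin{enumerate}[label=\textup{Stage \Roman*.},leftmargin=*]
\item \emph{The connection} (Subsection~\ref{ss:connection}). We encode
$(\tilde f,g)$ in a connection that is flat away from a small disc.
\item \emph{The estimate} (Subsection~\ref{ss:length}). A section with energy
$E$ outside that disc gives a cross of size close to $\sqrt E$.
\item \emph{Existence} (Subsections~\ref{ss:constant}--\ref{ss:spectral}). We
count constant sections and deform the count to obtain a section of controlled
energy.
\end{enumerate}

\noindent{\it Order of choices.}
The smooth maps $\tilde f$ and $g$ are fixed throughout this section. They
determine a constant $C$. The collar width $\eta$ is chosen afterwards, and is
sent to zero at the end of each proof. Uniform limits of the maps are taken only
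in Section~\ref{s:homeo}.

\subsection{Setup}\label{ss:setup}
Our convention is $\omega(X_H,\cdot)=-dH$. Hamiltonians are one-periodic in time
when they generate elements of $\tHam(M)$, and have mean zero at each time. The
Hofer pseudo-norm $\|\tilde\phi\|$ is the infimum of $\int_0^1\osc H_t\,dt$ over
the Hamiltonians generating $\tilde\phi$. The group $\Symp(M)$ acts on $\tHam(M)$
by conjugation, and
\begin{equation}\label{e:comm}
 [\tilde f^{-1},g]=\tilde f\,[\tilde f,g]^{-1}\tilde f^{-1},
 \qquad
 [\tilde f,g^m]=\prod_{i=m-1}^{0}g^{-i}[\tilde f,g]\,g^{i},
\end{equation}
where $i$ decreases from left to right.

\subsubsection*{Nielsen classes}
A \emph{class} of a continuous map $g$ is a component $\nu$ of the space of paths
$\beta$ with $\beta(1)=g(\beta(0))$. The fixed points whose constant paths lie in
$\nu$ form a Nielsen class. Its fixed point index $i(g,\nu)$ is a homotopy
invariant, and $\sum_\nu i(g,\nu)=L(g)$ \cite{Jiang}. The class is
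\emph{essential} if $i(g,\nu)\ne0$. We identify the classes of uniformly close
maps by the homotopy along short geodesics.

Define $\delta_\nu(f,g)\ge\delta(f,g)$ by requiring $\beta\in\nu$. Reversing
$\alpha$ gives $\delta_\nu(f^{-1},g)=\delta_\nu(f,g)$. Appending short geodesics
shows that $\delta$ and $\delta_\nu$ are continuous in the uniform topology.

\subsubsection*{Spectral invariants}
Floer homology is used only when $M$ is symplectically aspherical or positively
monotone. The latter means that $\omega$ is a positive multiple of $c_1$ on
$\pi_2(M)$ and does not vanish there. Coefficients are rational. In the
aspherical case $QH_*(M)=H_*(M)$. In the monotone case
$QH_*(M)=H_*(M)\otimes\Q[q^{\pm1}]$, where $\deg q=2N$ and $N$ is the minimal
Chern number. Let $\rho>0$ generate $\omega(\pi_2(M))$.

The Floer complex of a nondegenerate $H$ is generated by capped one-periodic
orbits $\bar x=(x,w)$, with action
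\[
 \A_H(\bar x)=\int_0^1H_t(x(t))\,dt-\int w^*\omega.
\]
We grade it so that the isomorphism $\PSS\colon QH_*(M)\to HF_*(H)$ of \cite{PSS}
preserves degrees. In the monotone case, recapping changes the pair (degree,
action) by a multiple of $(2N,\rho)$.

For a homogeneous $a\ne0$, the spectral invariant $c(a,\tilde\phi_H)$ is the
lowest action level of a cycle representing $\PSS(a)$. It extends to $\tHam(M)$
and has the following properties; see \cite{Sch} and \cite[Chapter~12]{MS}.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} It is $1$-Lipschitz for the Hofer pseudo-metric, and
$c([M],\tilde\phi_H)\le\int_0^1\max H_t\,dt$.
\item\label{S2} $c(a*b,\tilde\phi\tilde\psi)\le c(a,\tilde\phi)+c(b,\tilde\psi)$
whenever $a*b\neq0$.
\item\label{S3} $c(g_*a,g\tilde\phi g^{-1})=c(a,\tilde\phi)$ for $g\in\Symp(M)$.
\item\label{S4} $c([M],\id)=0$ and $c(qa,\tilde\phi)=c(a,\tilde\phi)+\rho$.
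\end{enumerate}
The spectral pseudo-norm is
$\gamma(\tilde\phi)=c([M],\tilde\phi)+c([M],\tilde\phi^{-1})$. For
$a\in QH_{2n}(M)$, multiplication by $a$ preserves degrees. Its supertrace over
the coefficient ring is therefore a rational number, which we denote $\str(a)$.
In particular $\str([M])=\chi(M)$.

\subsection{The flat connection}\label{ss:connection}
Let $\Sigma=\R^2/\Z^2$, with holomorphic coordinate $s+it$ and origin $o$. Let
$D_\eta$ be the open disc of radius $\eta$ about $o$. Define a bundle
$P\to\Sigma$ by
\[
 P=(\R^2\times M)/\!\sim,\qquad (s,t,x)\sim(s+1,t,g(x))\sim(s,t+1,x).
\]
The form $\omega$ descends to a closed two-form on $P$. A section is a map $u$
satisfying
\[
 u(s+1,t)=g(u(s,t)),\qquad u(s,t+1)=u(s,t).
\]
Its \emph{class} is the class of the path $u(\cdot,\frac12)$.

A \emph{connection form} is a one-form $\kappa=A\,ds+B\,dt$ on $P$ that vanishes
on the fibers. Its curvature is
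\[
 R_\kappa=\bigl(\partial_sB-\partial_tA+\omega(X_A,X_B)\bigr)\,ds\wedge dt.
\]
Given a family $J$ of compatible almost complex structures on the fibers, we
consider the equation
\begin{equation}\label{e:cr}
 \partial_su-X_A+J(\partial_tu-X_B)=0.
\end{equation}
Expanding $\omega(\partial_su-X_A,\partial_tu-X_B)$ shows that a solution satisfies
\begin{equation}\label{e:energy}
 |\partial_su-X_A|_J^2\,ds\wedge dt=u^*\omega-d(u^*\kappa)+u^*R_\kappa.
\end{equation}
The energy $E(u)$ is the integral of the left side.

Let $F$ generate $\tilde f$, and let $(f_\tau)_{\tau\in\R}$ be its isotopy, so that
$f_{\tau+1}=f_\tau f$. Choose a smooth real function $\sigma$ on
$([0,1]\times\R)\setminus\Z^2$ with the following properties.
\begin{itemize}
\item $\sigma(s,t+1)=\sigma(s,t)+1$.
\item $\sigma=0$ near the open sides $\{0,1\}\times(0,1)$.
\item Near each lattice point, $\sigma$ depends only on the polar angle.
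\end{itemize}
The form $\kappa_0=F_\sigma\,d\sigma$ vanishes near the punctured circle $s=0$. It
therefore defines a connection form over $\Sigma\setminus\{o\}$, and
$R_{\kappa_0}=0$. Near $o$ we use the cylindrical coordinates given by
$s+it=-i\,e^{2\pi(r+i\theta)}$.

\begin{lemma}[The end of the connection]\label{l:flat}
Let $H$ generate $[\tilde f,g]$, and let $\eta>0$ be small. There is a connection
form over $\Sigma\setminus\{o\}$ with zero curvature that equals $\kappa_0$
outside $D_\eta$ and equals $H_\theta\,d\theta$ near $o$.
\end{lemma}

\begin{proof}
Near $o$ we have $\kappa_0=H^0_\theta\,d\theta$ for some Hamiltonian $H^0$. Follow
a small circle counterclockwise from its lowest point. On its right half,
$\sigma$ goes from $-1$ to $0$, so $H^0$ generates $\tilde f$. On its left half
the connection form is $(F_\sigma\circ g)\,d\sigma$, where $\sigma$ is evaluated
at $(s+1,t)$ and goes from $0$ to $-1$. There $H^0$ generates
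$g^{-1}\tilde f^{-1}g$. Thus $H^0$ generates $[\tilde f,g]$.

Choose a homotopy $\phi_{r,\theta}$, with fixed endpoints, from the isotopy of $H$
to that of $H^0$. Let it depend on $r$ only in an annulus contained in $D_\eta$.
Take the mean-zero Hamiltonians of $\partial_r\phi$ and $\partial_\theta\phi$ as
the coefficients of $dr$ and $d\theta$. Since mixed derivatives commute, the
curvature has zero Hamiltonian vector field, so it is constant on each fiber. It
also has mean zero, and hence vanishes.
\end{proof}

\subsection{The length--area estimate}\label{ss:length}
Let $Q$ be the square $[0,1]^2$ with its corners removed, and put
$Q_\eta=[\eta,1-\eta]^2$. Fix one smooth family $J^1$ over $\Sigma$. The function
$\sigma$ is bounded on $Q$, so the structures $f_\sigma^*J^1$ lie in a compact
family.

The compatible complex structures on a symplectic vector space form a symmetric
space in which any two points are joined by a unique geodesic. Move from
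$f_\sigma^*J^1$ to $J_0$ along these geodesics, using a cutoff function that
equals one on $Q_\eta$ and is supported in the open square. This gives a smooth
family $J^\eta$ over $\Sigma$ such that
\begin{equation}\label{e:adapted}
 f_\sigma^*J^\eta=J_0\ \text{ over }Q_\eta,
 \qquad
 |\xi|_{J_0}\le C\,|\xi|_{f_\sigma^*J^\eta}\ \text{ over }Q.
\end{equation}
By compactness, $C$ can be chosen independently of $\eta$. We call a pair
$(\kappa,J)$ \emph{$\eta$-adapted} if it equals $(\kappa_0,J^\eta)$ outside
$D_\eta$.

\begin{lemma}[Small energy gives a small cross]\label{l:length}
Let $(\kappa,J)$ be $\eta$-adapted. Suppose that \eqref{e:cr} has a solution over
$\Sigma\setminus D_\eta$ of class $\nu$ and energy at most $E$. Then
\[
 \delta_\nu(f,g)\le\frac{1+C\sqrt{2\eta}}{1-2\eta}\,\sqrt E .
\]
\end{lemma}

\begin{proof}
Let $u$ be the solution, and put $v=f_\sigma^{-1}(u)$ on the part of $Q$ outside
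$D_\eta$. Then
\[
 du-X_{F_\sigma}\,d\sigma=Df_\sigma(dv).
\]
Hence $v$ is holomorphic for $J'=f_\sigma^*J^\eta$, and both
$|\partial_sv|_{J'}^2$ and $|\partial_tv|_{J'}^2$ equal the energy density of $u$.
The properties of $\sigma$ give
\begin{equation}\label{e:sides}
 v(1,t)=g(v(0,t)),\qquad v(s,0)=f(v(s,1)).
\end{equation}

The strip $[0,1]\times[\eta,1-\eta]$ misses $D_\eta$. It consists of $Q_\eta$ and a
set of area at most $2\eta$. Applying \eqref{e:adapted} and the Cauchy--Schwarz
inequality on these two sets separately, we obtain
\[
 \int_\eta^{1-\eta}\!\!\int_0^1|\partial_sv|_{J_0}\,ds\,dt
 \le\sqrt E+C\sqrt{2\eta}\,\sqrt E .
\]
So for some $t_0\in[\eta,1-\eta]$ the length of $\beta=v(\cdot,t_0)$ is at most the
claimed bound. In the same way, for some $s_0\in[\eta,1-\eta]$, the path
$\alpha(t)=v(s_0,1-t)$ obeys that bound. Both paths contain $v(s_0,t_0)$, so by
\eqref{e:sides} they form a cross.

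Finally, the paths $f_{\lambda\sigma}^{-1}(u(\cdot,t_0))$, for $\lambda\in[0,1]$,
have fixed endpoints. They join $u(\cdot,t_0)$ to $\beta$, so $\beta\in\nu$.
\end{proof}

\subsection{Constant sections}\label{ss:constant}
Both sides of the inequalities below are continuous under $C^\infty$-small
Hamiltonian perturbations of $g$. We may therefore assume, for the rest of this
section, that all fixed points of $g$ are nondegenerate. The next computation is
that of \cite{IP}; we include its proof.

\begin{lemma}[Sections of area zero]\label{l:constant}
Let $\kappa=0$, and let $J$ be any smooth family over $\Sigma$. The solutions of
\eqref{e:cr} with $\int u^*\omega\le0$ are the constant sections at the points
$x\in\Fix(g)$. Each is regular of index zero and has sign
$\operatorname{sign}\det(1-dg_x)$.
\end{lemma}

\begin{proof}
By \eqref{e:energy} the energy equals $\int u^*\omega$, which proves the first
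assertion. Put $S=dg_x$. The linearized operator at $x$ is
$\partial_s+J\partial_t$, acting on maps $\xi\colon\R^2\to T_xM$ with
\[
 \xi(s+1,t)=S\xi(s,t),\qquad \xi(s,t+1)=\xi(s,t).
\]
This bundle is pulled back from a circle, so the index is zero. The primitive
$\frac12\omega(\xi,d\xi)$ of $\xi^*\omega$ descends to $\Sigma$. An element of the
kernel thus has zero energy and is constant. So the kernel is $\ker(1-S)$, for
every symplectic matrix $S$ and every $J$. This proves regularity, and shows that
the sign depends only on $S$.

If $S$ is unitary without eigenvalue one, we may take $J$ constant. The operator
is then complex linear, so its sign is $+1$, and $\det(1-S)>0$. Join a general $S$
to such a matrix by a path along which $\det(1-S)$ has only simple zeros, and take
$J$ independent of $t$. The operators split according to the decomposition into
$t$-independent maps and maps of mean zero in $t$. They are invertible on the
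second summand. On the first summand they equal $d/ds$, which is equivalent, up to
an invertible summand, to the matrix $1-S$. Hence the sign changes exactly when
$\det(1-S)$ does.
\end{proof}

\subsection{The Hofer inequality}\label{ss:hofer}
Here $M$ is any closed connected symplectic manifold. We use three properties of
genus one Gromov--Witten invariants \cite{FO,LT}. They are invariant under
deformation of the symplectic and almost complex structures. They vanish when the
space of stable maps is empty. They equal the signed count when that space
consists of finitely many regular embedded curves.

\begin{proposition}[Hofer bound]\label{p:hofer}
If $L(g)\ne0$, then $2\,\delta(f,g)^2\le\|[\tilde f,g]\|$.
\end{proposition}

\begin{proof}
A smooth pair $(\kappa,J)$ over $\Sigma$ determines an almost complex structure on
$P$. The projection to $\Sigma$ is holomorphic, and the holomorphic sections are
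the solutions of \eqref{e:cr}. For large $\lambda$ this structure is compatible
with the symplectic form $\omega-d\kappa+\lambda\,ds\wedge dt$
\cite[Chapter~8]{MS}. All these structures are deformation equivalent.

A genus one stable map of degree one over $\Sigma$ consists of a section and of
spheres contained in fibers. If its total $\omega$-area is zero, then the section
has $\int u^*\omega\le0$.

Take first $\kappa=0$. By Lemma~\ref{l:constant}, the stable maps of this kind are
the constant sections. They are regular, and their signs add up to $L(g)\neq0$.
Hence the homology class of some constant section has nonzero Gromov--Witten
invariant. It follows that, for \emph{every} smooth pair $(\kappa,J)$, equation
\eqref{e:cr} has a solution with $\int u^*\omega\le0$.

Let $H$ generate $[\tilde f,g]$, and take the connection form of
Lemma~\ref{l:flat}. Near $o$ replace $H_\theta\,d\theta$ by
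$b(r)H_\theta\,d\theta$, where $b$ increases from $0$ to $1$. The result $\kappa$
is smooth over $\Sigma$ and has curvature $b'(r)H_\theta\,dr\wedge d\theta$. The
pair $(\kappa,J^\eta)$ is $\eta$-adapted. By \eqref{e:energy}, the solution just
found satisfies
\[
 E(u)\le\int_0^1\max H_\theta\,d\theta .
\]
Apply Lemma~\ref{l:length} and let $\eta\to0$. We obtain
$\delta(f,g)^2\le\int_0^1\max H_\theta\,d\theta$.

By \eqref{e:comm}, the element $[\tilde f^{-1},g]$ is conjugate to
$[\tilde f,g]^{-1}$. The same bound for $\tilde f^{-1}$ therefore gives
$\delta(f,g)^2\le-\int_0^1\min H_\theta\,d\theta$. Add the two inequalities and
take the infimum over $H$.
\end{proof}

\subsection{The spectral inequality}\label{ss:spectral}
We now leave the puncture open and insert a Floer cycle there.

\begin{proposition}[Spectral bounds]\label{p:spectral}
Let $M$ be symplectically aspherical or positively monotone.
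\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\nu$ is an essential class of $g$, then
$2\,\delta_\nu(f,g)^2\le\gamma([\tilde f,g])$.
\item Suppose that $M$ is simply connected and $g\in\Ham(M)$. If
$a\in QH_{2n}(M)$ and $\str(a)\ne0$, then $\delta(f,g)^2\le c(a,[\tilde f,g])$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a) put $a=[M]$. In case (b) let $\nu$ be the only class of $g$. We shall
prove that in both cases
\begin{equation}\label{e:oneside}
 \delta_\nu(f,g)^2\le c(a,[\tilde f,g]).
\end{equation}
This is (b). For (a), add \eqref{e:oneside} to the same inequality for
$\tilde f^{-1}$, and use \eqref{e:comm} and \ref{S3}.

\emph{Step 1: the moduli spaces.}
Start with the connection form of Lemma~\ref{l:flat}. Change it slightly inside
$D_\eta$ so that near $o$ it equals $H'_\theta\,d\theta$, where $H'$ is
nondegenerate and $|H'-H|<\eta$. Change $J^\eta$ inside $D_\eta$ so that near $o$
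it is independent of $r$ and regular for $H'$. A further small perturbation of
$\kappa$, on an open subset of $D_\eta\setminus\{o\}$, makes every solution of
\eqref{e:cr} regular; this is the usual transversality for sections
\cite[Chapter~8]{MS}. The resulting pair is $\eta$-adapted, and we may arrange that
\[
 \int_\Sigma\max_M|R_\kappa|<\eta .
\]

For a capped orbit $\bar x=(x,w)$ of $H'$, consider the solutions $u$ over
$\Sigma\setminus\{o\}$ that have class $\nu$ and converge to $x$ as
$r\to-\infty$. Attaching $w$ gives a closed section $u\#w$. Let
$\mathcal M(\bar x)$ consist of those $u$ for which both $\omega$ and the first
Chern class of the vertical tangent bundle vanish on $u\#w$. This is an oriented
manifold of dimension $\deg\bar x-2n$. Integrating \eqref{e:energy} gives
\begin{equation}\label{e:action}
 E(u)=\A_{H'}(\bar x)+\int u^*R_\kappa\le\A_{H'}(\bar x)+\eta
 \qquad\bigl(u\in\mathcal M(\bar x)\bigr).
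\end{equation}

\emph{Step 2: a cocycle.}
In the aspherical case there are no sphere bubbles. In the monotone case a bubble
lowers the index of the remaining configuration by at least two. So, by
\eqref{e:action} and regularity, the zero-dimensional spaces $\mathcal M(\bar x)$
are finite. The one-dimensional spaces are compactified by breaking off a Floer
trajectory at $o$. The signed count
\[
 Z(\bar x)=\#\mathcal M(\bar x),\qquad\deg\bar x=2n,
\]
therefore vanishes on boundaries, and defines a linear function on $HF_{2n}(H')$.

\emph{Step 3: its value on $a$.}
Glue the caps defining $\PSS(a)$ to the puncture, as in \cite{PSS} and
\cite[Chapter~12]{MS}. This identifies $Z(\PSS(a))$ with a count of sections over
the closed torus, constrained by $a$ at the point $o$. The usual cobordism argument
shows that this count does not depend on the regular pair $(\kappa,J)$ over
$\Sigma$.

In case (a) there is no constraint, and we count the sections of class $\nu$ with
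zero area and zero Chern number. Taking $\kappa=0$ and using
Lemma~\ref{l:constant}, we find
\[
 Z(\PSS([M]))=\pm\, i(g,\nu)\ne0 .
\]

In case (b), a Hamiltonian isotopy from the identity to $g$ identifies $P$ with
$\Sigma\times M$, and changes $\omega$ by the differential of a connection form.
Write $a=\sum_ja_jq^j$ with $a_j\in H_{2n-2Nj}(M)$. The count is then the sum over
$j$ of the numbers of perturbed holomorphic maps $\Sigma\to M$ of Chern number $Nj$
that send $o$ to a cycle representing $a_j$. The complex structure of $\Sigma$ is
fixed. By the composition law of Ruan and Tian \cite{RT}, each of these numbers
equals the genus zero three-point invariant with $a_j$ inserted at one point and
the class of the diagonal at the other two. Their sum is the supertrace of quantum
multiplication by $a$. Thus
\[
 Z(\PSS(a))=\pm\str(a)\ne0 .
\]

\emph{Step 4: the estimate.}
By \ref{S1}, the class $\PSS(a)$ is represented by a cycle all of whose generators
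have action at most $c(a,[\tilde f,g])+\eta$. By Step 3, one of these generators has
$\mathcal M(\bar x)\ne\emptyset$. By \eqref{e:action}, there is a solution of class
$\nu$ with energy at most $c(a,[\tilde f,g])+2\eta$. Lemma~\ref{l:length} gives
\eqref{e:oneside} as $\eta\to0$.
\end{proof}

A map with $L(g)\neq0$ has an essential class. Theorem~\ref{t:ineq} therefore
follows from Propositions~\ref{p:hofer} and~\ref{p:spectral}(a).

\section{Commuting homeomorphisms}\label{s:homeo}

\subsection{Uniform limits}
If homeomorphisms of $M$ converge uniformly to a homeomorphism, then so do their
inverses. Hence the commutators of approximations to a commuting pair converge
uniformly to the identity.

\begin{lemma}[Limits of crosses]\label{l:limit}
Suppose that $f_k\to f$ and $g_k\to g$ uniformly. If $\delta(f_k,g_k)\to0$, then $f$
and $g$ have a common fixed point. If $\delta_\nu(f_k,g_k)\to0$, they have one in the
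class $\nu$.
\end{lemma}

\begin{proof}
Choose $r_k$-crosses $(\alpha_k,\beta_k)$ with $r_k\to0$. The two paths meet, so along
a subsequence both converge uniformly to the same constant path, at a point $z$. The
endpoint conditions give $f(z)=z=g(z)$. For large $k$ the path $\beta_k$ lies in a
small convex ball about $z$, so its class is that of the constant path at $z$.
\end{proof}

\subsection{Flows}\label{ss:flows}
We use the uniqueness theorem of Viterbo \cite{Vit} and Buhovsky--Seyfaddini
\cite{BS}. It states that if mean-zero Hamiltonians converge uniformly, and their
isotopies converge uniformly to the constant isotopy $\id$, then the limit of the
Hamiltonians is zero.

\begin{proof}[Proof of Theorem~\ref{t:flows}]
Let $(f^k_t)_{t\in[0,1]}$ be smooth isotopies converging to the flow $(f_t)$, whose
Hamiltonians $F^k$ converge uniformly. Let $g_k\to g$ be symplectomorphisms. The
isotopy $(g_k^{-1}f^k_tg_k)^{-1}f^k_t$ converges uniformly to the identity. It is
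generated by
\[
 (F^k_t-F^k_t\circ g_k)\circ g_k^{-1}f^k_tg_k .
\]
These Hamiltonians converge uniformly, so they converge to zero.

Fix $\tau\in(0,1]$, and let $\tilde f^k_\tau$ be the class of the path
$(f^k_t)_{t\le\tau}$. We have shown that $\|[\tilde f^k_\tau,g_k]\|\to0$. Also
$L(g_k)=L(g)\neq0$ for large $k$. By Proposition~\ref{p:hofer} and
Lemma~\ref{l:limit}, the compact set $\Fix(f_\tau)\cap\Fix(g)$ is nonempty. For
$\tau=2^{-j}$ these sets decrease with $j$. A point of their intersection is fixed
by $g$ and, by continuity, by the whole flow.

Now let $\chi(M)\ne0$, and let $(g_t)$ be a second topological Hamiltonian flow
commuting with the first. Each $g_{2^{-j}}$ has Lefschetz number $\chi(M)$. Apply the
first part to these maps and take a decreasing intersection again.
\end{proof}

\subsection{Aspherical manifolds}\label{ss:aspherical}
On a symplectically aspherical manifold, $\gamma$ descends to $\Ham(M)$ \cite{Sch}.
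Buhovsky, Humili\`ere and Seyfaddini \cite{BHS2} proved that it is continuous there in
the uniform topology.

\begin{proof}[Proof of Theorem~\ref{t:asph}]
Choose $f_k\in\Ham(M)$ and $g_k\in\Symp(M)$ converging to $f$ and $g$, and choose any
lifts $\tilde f_k$. The commutators converge uniformly to the identity, so
$\gamma([\tilde f_k,g_k])\to0$. An essential class $\nu$ of $g$ is essential for $g_k$
when $k$ is large. Proposition~\ref{p:spectral}(a) gives $\delta_\nu(f_k,g_k)\to0$, and
Lemma~\ref{l:limit} gives a common fixed point in the class $\nu$. If $g$ is
Hamiltonian, then $L(g)=\chi(M)$, which proves the last assertion.
\end{proof}

\subsection{Simply connected monotone manifolds}\label{ss:monotone}
The following statement takes the place of the continuity of $\gamma$. It is proved in
Appendix~\ref{a:units}.

\begin{proposition}[Invertible classes of small action]\label{p:units}
Let $M$ be simply connected and positively monotone. Suppose that
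$\tilde h_k\in\tHam(M)$ and that $h_k\to\id$ uniformly. Put
$\tilde e_k=\tilde h_k\times\tilde h_k^{-1}$. For every $\varepsilon>0$ and all large
$k$, there is an invertible class $a_k\in QH_*(M\times M)$, homogeneous of even degree,
such that
\[
 c(a_k,\tilde e_k)+c(a_k^{-1},\tilde e_k^{-1})<\varepsilon .
\]
\end{proposition}

\begin{proof}[Proof of the first assertion of Theorem~\ref{t:mono}]
The manifold $X=M\times M$ is simply connected and monotone, with minimal Chern number
$N$ and with $\chi(X)\ne0$. Let $d$ be its dimension and $B$ its total Betti number.
Choose Hamiltonian diffeomorphisms $f_k\to f$ and $g_k\to g$, and lifts $\tilde f_k$.
Put
\[
 \tilde\Phi_k=\tilde f_k\times\tilde f_k^{-1},\qquad G_k=g_k\times g_k,\qquad
 \tilde h_k=[\tilde f_k,g_k].
\]
By \eqref{e:comm}, the element $[\tilde\Phi_k,G_k]$ is conjugate in $\tHam(X)$ to
$\tilde h_k\times\tilde h_k^{-1}$. Fix $\varepsilon>0$, let $k$ be large, and take $a_k$
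from Proposition~\ref{p:units}. We now drop the index $k$.

The number $\deg a-d$ is even, so $b=q^ma^N$ has degree $d$ for some $m\in\Z$.
Hamiltonian diffeomorphisms act trivially on homology. Hence \eqref{e:comm} and
\ref{S2}--\ref{S4} give
\[
 c\bigl(b,[\tilde\Phi,G^N]\bigr)+c\bigl(b^{-1},[\tilde\Phi^{-1},G^N]\bigr)<N\varepsilon .
\]
One of the two terms is less than $N\varepsilon$. Replacing $(b,\tilde\Phi)$ by
$(b^{-1},\tilde\Phi^{-1})$ does not change $\delta$, so we may assume that it is the
first. By \eqref{e:comm} and \ref{S2} again,
\[
 c\bigl(b^j,[\tilde\Phi,G^{Nj}]\bigr)<jN\varepsilon\qquad(j\ge1).
\]

After setting $q=1$, multiplication by $b$ is an invertible, parity-preserving operator
on a vector space of dimension $B$. By the Cayley--Hamilton theorem, the identity is a
linear combination of its first $B$ positive powers. The identity has supertrace
$\chi(X)\ne0$, so $\str(b^j)\ne0$ for some $1\le j\le B$.
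Proposition~\ref{p:spectral}(b) now gives
\[
 \delta(\Phi,G^{Nj})^2<BN\varepsilon .
\]

Let $\varepsilon\to0$ and $k\to\infty$ along a subsequence on which $j$ is constant. By
Lemma~\ref{l:limit}, the maps $f\times f^{-1}$ and $g^{Nj}\times g^{Nj}$ have a common
fixed point. Its first coordinate is fixed by $f$ and by $g^{Nj}$.
\end{proof}

\subsection{Projective space}\label{ss:projective}
On $\CP^n$ we use the following form of $C^0$-continuity. If $h_k\to\id$ uniformly in
$\Ham(\CP^n)$, then there are lifts $\tilde h_k$ with $\gamma(\tilde h_k)\to0$. This is
due to Shelukhin \cite{Shel}; for a proof with coefficients of characteristic zero, see
Kawamoto \cite{Kaw}.

\begin{proof}[Proof of the second assertion of Theorem~\ref{t:mono}]
The Maslov index of a Hamiltonian loop defines a homomorphism
$I\colon\pi_1\Ham(\CP^n)\to\Z/(n+1)$, which is invariant under symplectic conjugation.
Suppose that $I(\ell)=0$. Then $\ell$ acts on capped loops so as to identify the Floer
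complexes of $\tilde\phi$ and $\ell\tilde\phi$, preserving degrees and shifting actions
by a constant independent of $\tilde\phi$ \cite{Sei}. The space $QH_{2n}(\CP^n)$ is
spanned by the fundamental class. So the difference
$c([M],\ell\tilde\phi)-c([M],\tilde\phi)$ is that constant. Taking $\tilde\phi=\id$ and
$\tilde\phi=\ell^{-1}$ gives $\gamma(\ell)=0$.

Choose Hamiltonian approximations $f_k,g_k$. Write
\[
 [\tilde f_k,g_k]=\ell_k\tilde h_k,\qquad
 \ell_k\in\pi_1\Ham(\CP^n),\qquad\gamma(\tilde h_k)\to0 .
\]
Loops are central in $\tHam(\CP^n)$. So, by \eqref{e:comm}, the element
$[\tilde f_k,g_k^{n+1}]$ is the product of $\ell_k^{n+1}$ and of $n+1$ conjugates of
$\tilde h_k$. Since $I(\ell_k^{n+1})=0$, it follows that
\[
 \gamma\bigl([\tilde f_k,g_k^{n+1}]\bigr)\le(n+1)\,\gamma(\tilde h_k)\longrightarrow0 .
\]
The Lefschetz number of $g_k^{n+1}$ is $n+1$. By Theorem~\ref{t:ineq} and
Lemma~\ref{l:limit}, the maps $f$ and $g^{n+1}$ have a common fixed point.
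\end{proof}

\subsection{Examples}
The following smooth examples show the role of the hypotheses.
\begin{enumerate}
\item \emph{The period $n+1$ occurs.} Let $\zeta=e^{2\pi i/(n+1)}$. On $\CP^n$, let
$f=\operatorname{diag}(1,\zeta,\dots,\zeta^n)$, and let $g$ permute the homogeneous
coordinates cyclically. These maps commute. The set $\Fix(f)$ consists of the $n+1$
coordinate points and is a single orbit of $g$.

\item \emph{The Euler characteristic matters.} Give $(\R/2\pi\Z)^4$ the form
$\sum dx_i\wedge dy_i$. Let $f$ and $g$ be the time-one maps of $\cos x_1+\cos x_2$ and
of $\sin x_1$, whose flows commute. Then $\Fix(f)=\{\sin x_1=\sin x_2=0\}$. On this set
$g$ translates $y_1$ by $\pm1$, and so has no periodic point.

\item \emph{The map $f$ must be Hamiltonian in Theorem~\ref{t:asph}.} On a standard
torus, $g=-\id$ has nonzero Lefschetz number. It commutes with translation by a point of
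order two, which is symplectic and has no fixed point.
\end{enumerate}

\appendix
\section{Invertible classes for maps near the identity}\label{a:units}
We prove Proposition~\ref{p:units}, with $8\varepsilon$ in place of $\varepsilon$. Put
$X=M\times M$ and $d=\dim X$. The first two steps follow \cite{BHS2} and \cite{Sey}.
Simple connectivity then makes the top generator of the Floer complex a cycle, and a
constant pair of pants shows that its class is invertible.

\begin{proof}[Proof of Proposition~\ref{p:units}]
\emph{Step 1: making the map trivial on a ball.}
Choose a Darboux chart centered at a point $x_0\in M$. The exchange $(x,y)\mapsto(y,x)$
of $\C^n\times\C^n$ is unitary. It is therefore the time-one map of a quadratic
Hamiltonian whose flow preserves round balls. Cutting this Hamiltonian off in a small ball
gives $\tilde\vartheta\in\tHam(X)$ with $\|\tilde\vartheta\|<\varepsilon$, such that
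$\vartheta$ is the exchange near $(x_0,x_0)$. Put
\[
 \tilde\xi_k=(h_k\times\id)\,\tilde\vartheta\,(h_k\times\id)^{-1}\,\tilde\vartheta^{-1},
 \qquad \tilde\psi_k=\tilde\xi_k^{-1}\tilde e_k .
\]
Then $\|\tilde\xi_k\|<2\varepsilon$, and $\psi_k\to\id$ uniformly. On a fixed small ball
$U$ about $(x_0,x_0)$, and for all large $k$, the map $\xi_k$ is the composite
\[
 (x,y)\mapsto(y,x)\mapsto(h_k^{-1}y,x)\mapsto(x,h_k^{-1}y)\mapsto(h_kx,h_k^{-1}y).
\]
Thus $\psi_k$ is the identity on $U$.

\emph{Step 2: the generators.}
There is a Morse function $K$ on $X$ with a single local maximum $p$ and no critical point
of index $d-1$. For $d\ge6$ this follows from simple connectivity \cite{Smale}. The only
other case is $X=S^2\times S^2$, where a sum of height functions will do. After composing
with a diffeomorphism, we may assume that all critical points lie in $U$.

Normalize $K$ to have mean zero, and rescale it so that
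$\osc K<\min(\varepsilon,\rho/4)$. Take it so small in $C^2$ that the time-one and time-two
maps fix only the critical points, and that these are nondegenerate with Floer degree equal
to the Morse index. Let $\tilde\phi$ be the element generated by $K$.

Choose an open neighborhood $U'$ of the critical set that stays in $U$ under the flow of
$K$ for times in $[0,2]$. Outside $U'$, the displacements of $\phi$ and $\phi^2$ have a
positive lower bound. Fix a large $k$ and write $\tilde\psi=\tilde\psi_k$. Then the three
maps
\[
 \psi\phi,\qquad\psi^{-1}\phi,\qquad\psi\phi\,\psi^{-1}\phi
\]
fix exactly the critical points of $K$. Near these points they agree with $\phi$, $\phi$
and $\phi^2$ respectively.

The orbits of $\tilde\psi$ through $U$ form a continuous family of contractible loops. Since
$U$ is a ball, we can cap them continuously. They are critical points of the action
functional, so they all have the same action $A_0$. Their linearized flows are loops of
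symplectic matrices, all with the same Maslov index. Hence, for some $m\in\Z$, a critical
point $x$ gives generators with the following degrees and actions:
\[
\begin{array}{c|c|c}
 &\text{degree}&\text{action}\\ \hline
 \tilde\psi\tilde\phi&\ind(x)+2m&K(x)+A_0\\
 \tilde\psi^{-1}\tilde\phi&\ind(x)-2m&K(x)-A_0\\
 \tilde\psi\tilde\phi\tilde\psi^{-1}\tilde\phi&\ind(x)&2K(x).
\end{array}
\]
Every other generator is a recapping $q^jx$, which adds $(2Nj,j\rho)$ to these values. Let
$z$, $z'$ and $z''$ be the generators given by $p$ in the three rows.

\emph{Step 3: three cycles.}
A generator $q^jx$ of degree $\deg z-1$ satisfies $\ind(x)+2Nj=d-1$. There is no critical
point of index $d-1$, and no index exceeds $d$, so $j\ge1$. The action of $q^jx$ then exceeds
that of $z$. The differential lowers action, so $z$ is a cycle. The same argument applies
to $z'$.

In the third complex, every generator of degree $d$ other than $z''$ has $j\geq1$, and so has
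action greater than $2K(p)+\rho/2$. The element
$\tilde\psi\tilde\phi\tilde\psi^{-1}\tilde\phi$ is a product of two conjugates of
$\tilde\phi$. By \ref{S1}--\ref{S3}, its spectral invariant for $[X]$ is at most $2K(p)$.
Hence $z''$ is a cycle, and it represents a nonzero multiple of $[X]$.

\emph{Step 4: the product.}
Use a flat connection over the pair of pants, with input holonomies $\tilde\psi\tilde\phi$
and $\tilde\psi^{-1}\tilde\phi$. The actions of $z$ and $z'$ add up to that of $z''$. By
\eqref{e:energy}, a solution with inputs $z,z'$ and output $z''$ has energy zero, and so is
horizontal. There is exactly one such section, namely the one through the common fixed point
$p$. At energy zero there is no breaking or bubbling.

This section has index $\deg z+\deg z'-d-\deg z''=0$. An element of the kernel of its
linearized operator solves \eqref{e:cr} in a flat symplectic vector bundle and decays
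exponentially at the punctures. By \eqref{e:energy} it has energy zero. It is therefore
parallel, and so vanishes. Thus the section is regular.

Compute the product using a sufficiently small regular perturbation of this connection. By
compactness and regularity, the coefficient of $z''$ in $z*z'$ is $\pm1$. By the action gap
in Step 3, no other generator occurs. So $z*z'=\pm z''$.

\emph{Conclusion.}
Let $a$ and $a'$ be the quantum homology classes of $z$ and $z'$. They are homogeneous of even
degree, and $a*a'$ is a nonzero rational multiple of $[X]$. Thus $a$ is invertible, and
\[
 c(a,\tilde\psi\tilde\phi)+c(a^{-1},\tilde\psi^{-1}\tilde\phi)\le2K(p)<2\varepsilon .
\]
The elements $\tilde e_k$ and $\tilde e_k^{-1}$ are within Hofer distance $3\varepsilon$ of
$\tilde\psi\tilde\phi$ and $\tilde\psi^{-1}\tilde\phi$ respectively. By \ref{S1},
\[
 c(a,\tilde e_k)+c(a^{-1},\tilde e_k^{-1})<8\varepsilon .\qedhere
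\]
\end{proof}

\section*{Notation guide}
\begin{center}\small
\begin{tabular}{lll}
\hline
Symbol & Meaning & Where\\ \hline
$[\tilde f,g]$ & The commutator $(g^{-1}\tilde f^{-1}g)\tilde f$ & \S1.2\\
$\delta$, $\delta_\nu$ & Least size of a cross; the same within a class & \S1.2, \S\ref{ss:setup}\\
$i(g,\nu)$, $L(g)$ & Index of a class; Lefschetz number & \S\ref{ss:setup}\\
$c$, $\gamma$, $\|\cdot\|$ & Spectral invariant; spectral and Hofer pseudo-norms & \S\ref{ss:setup}\\
$N$, $\rho$, $q$ & Minimal Chern number; minimal area; Novikov variable & \S\ref{ss:setup}\\
$\str(a)$ & Supertrace of quantum multiplication by $a$ & \S\ref{ss:setup}\\
$P\to\Sigma$, $\kappa_0$ & Bundle over the torus; its flat connection form & \S\ref{ss:connection}\\
$\eta$, $J^\eta$ & Collar width; adapted almost complex structures & \S\ref{ss:length}\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{BLFM13}\small

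\bibitem[BLFM13]{BLFM} F.~B\'eguin, P.~Le Calvez, S.~Firmo and T.~Miernowski, \emph{Des points fixes communs pour des diff\'eomorphismes de $S^2$ qui commutent et pr\'eservent une mesure de probabilit\'e}, J. Inst. Math. Jussieu 12 (2013); arXiv:1107.0817.

\bibitem[Bon89]{Bon89} C.~Bonatti, \emph{Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$}, Ann. of Math. 129 (1989).

\bibitem[Bon90]{Bon90} C.~Bonatti, \emph{Diff\'eomorphismes commutants des surfaces et stabilit\'e des fibrations en tores}, Topology 29 (1990).

\bibitem[Bon92]{Bon92} C.~Bonatti, \emph{Champs de vecteurs analytiques commutants, en dimension 3 ou 4: existence de z\'eros communs}, Bol. Soc. Brasil. Mat. 22 (1992).

\bibitem[BHS18]{BHS1} L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. 213 (2018).

\bibitem[BHS21]{BHS2} L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. 380 (2021).

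\bibitem[BS13]{BS} L.~Buhovsky and S.~Seyfaddini, \emph{Uniqueness of generating Hamiltonians for topological Hamiltonian flows}, J. Symplectic Geom. 11 (2013).

\bibitem[\c{C}GG20]{CGG} E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel, \emph{Pseudo-rotations and holomorphic curves}, Selecta Math. 26 (2020).

\bibitem[Ent01]{Ent} M.~Entov, \emph{K-area, Hofer metric and geometry of conjugacy classes in Lie groups}, Invent. Math. 146 (2001).

\bibitem[FHP07a]{FHP1} J.~Franks, M.~Handel and K.~Parwani, \emph{Fixed points of abelian actions on $S^2$}, Ergodic Theory Dynam. Systems 27 (2007); arXiv:math/0509574.

\bibitem[FHP07b]{FHP2} J.~Franks, M.~Handel and K.~Parwani, \emph{Fixed points of abelian actions}, J. Mod. Dyn. 1 (2007); arXiv:math/0607557.

\bibitem[FO99]{FO} K.~Fukaya and K.~Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).

\bibitem[Ful53]{Ful} F.~B.~Fuller, \emph{The existence of periodic points}, Ann. of Math. 57 (1953).

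\bibitem[Han92]{Handel} M.~Handel, \emph{Commuting homeomorphisms of $S^2$}, Topology 31 (1992).

\bibitem[IP99]{IP} E.~Ionel and T.~Parker, \emph{Gromov invariants and symplectic maps}, Math. Ann. 314 (1999).

\bibitem[Jia83]{Jiang} B.~Jiang, \emph{Lectures on Nielsen fixed point theory}, Contemp. Math. 14, AMS, 1983.

\bibitem[JS24]{JS} D.~Joksimovi\'c and S.~Seyfaddini, \emph{A H\"older-type inequality between the $C^0$ distance and Hofer's metric}, Int. Math. Res. Not. (2024).

\bibitem[Kaw22]{Kaw} Y.~Kawamoto, \emph{On $C^0$-continuity of the spectral norm for symplectically non-aspherical manifolds}, Int. Math. Res. Not. (2022).

\bibitem[LT98]{LT} J.~Li and G.~Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds}, in Topics in symplectic 4-manifolds, International Press, 1998.

\bibitem[Lim64]{Lima} E.~Lima, \emph{Common singularities of commuting vector fields on 2-manifolds}, Comment. Math. Helv. 39 (1964).

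\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

\bibitem[OM07]{OM} Y.-G.~Oh and S.~M\"uller, \emph{The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology}, J. Symplectic Geom. 5 (2007).

\bibitem[PSS96]{PSS} S.~Piunikhin, D.~Salamon and M.~Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and symplectic geometry, Cambridge Univ. Press, 1996.

\bibitem[RT95]{RT} Y.~Ruan and G.~Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).

\bibitem[Sch00]{Sch} M.~Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000).

\bibitem[Sei97]{Sei} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Sey13]{Sey} S.~Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013).

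\bibitem[She22]{Shel} E.~Shelukhin, \emph{Viterbo conjecture for Zoll symmetric spaces}, Invent. Math. 230 (2022).

\bibitem[Sma62]{Smale} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).

\bibitem[Ton15]{Ton} D.~Tonkonog, \emph{Commuting symplectomorphisms and Dehn twists in divisors}, Geom. Topol. 19 (2015); arXiv:1405.4563.

\bibitem[Vit06]{Vit} C.~Viterbo, \emph{On the uniqueness of generating Hamiltonian for continuous limits of Hamiltonians flows}, Int. Math. Res. Not. (2006).

\end{thebibliography}
\end{document}
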